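\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tH}{\tilde{H}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Complements of amoebas and coamoebas]{On the homology of complements of amoebas and coamoebas}
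\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a hypersurface in a complex algebraic torus, we prove that the toric cycles attached to the components of the complement of its amoeba are homologically independent, and that they generate a direct summand.
Then, degenerating to an arrangement of subtori, we prove an analogous statement for coamoebas and deduce the volume bound conjectured by Passare.
Finally we turn to subvarieties of arbitrary codimension, proving Henriques' conjecture on the higher convexity of amoeba complements.
\end{abstract}

\maketitle

\section*{Introduction}

Let $f$ be a nonzero Laurent polynomial with Newton polytope $\Delta$. Let $V$ be its zero set in $T=(\C^*)^n$, and put $M=T\setminus V$. The \emph{amoeba} $\A$ of $V$ is its image under $\Log(z)=(\log|z_1|,\dots,\log|z_n|)$. The complement of the amoeba was described by Gelfand, Kapranov and Zelevinsky and by Forsberg, Passare and Tsikh:

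\begin{thmx}[{\cite[Chapter 6]{GKZ}, \cite{FPT}}]\label{thm:order}
Every component $C$ of $\R^n\setminus\A$ is convex. On $\Log^{-1}(C)$ one has $f=z^{\nu_C}e^{g_C}$, with $g_C$ holomorphic and $\nu_C\in\Delta\cap\Z^n$. The map $C\mapsto\nu_C$ is injective.
\end{thmx}

For $x\in C$, the compact torus $\Log^{-1}(x)$ defines a class in $H_n(M;\Z)$ that depends only on $C$. It is called the \emph{toric cycle} of $C$; the coefficients of the Laurent expansions of $1/f$ are periods over these cycles. It has been conjectured that the toric cycles are always linearly independent (see \cite{LP}). This is known for the components corresponding to the vertices of $\Delta$ \cite{MY}, for hyperplane arrangements in optimal position \cite{FPT}, and for plane curves whose amoeba has maximal area \cite{LP}. To our knowledge the general case was open, even for $n=2$.

In this paper we prove the conjecture, in a stronger integral form (see Theorem \ref{thm:toric}):

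\begin{thmx}\label{thm:B}
For every $f$, the toric cycles are linearly independent over every field. They form a basis of a direct summand of $H_n(M;\Z)$.
\end{thmx}

The case of a single vertex component is related to an idea of Moci and Pagaria \cite[Proposition 1.4 and Lemma 2.6]{MP}. Given an arrangement of subtori, they choose monomial coordinates in which a whole neighbourhood of the origin misses it. Alexander duality then splits the homology of the torus off that of the complement. Their argument applies to any hypersurface (Proposition \ref{prop:wedge}), and the empty region that it uses lies over a vertex component of $\R^n\setminus\A$.

We want all the empty regions to split off at once. To this end we change the equation, replacing $f$ by a product of many translates of $f$. The new point is that a relation among toric cycles survives this replacement, by continuation in the translation parameters (Lemma \ref{lem:translate}). By a construction of Purbhoo \cite{Pu}, the translates can be chosen so that a single monomial dominates on each cycle, and then the cycles do split off.

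Moreover, the same method applies to the \emph{coamoeba}, the image of $V$ under the argument map. Passare conjectured that the complement of its closure has at most $n!\Vol(\Delta)$ components (see \cite{FJ}). An argument is proposed in the preprint \cite{Ni}; we make no use of it, and we know of no published proof in arbitrary dimension. Each component carries a family of Euler--Mellin integrals \cite{NP,BFP}, whose independence is established in \cite{BFP} in special cases. We prove it in general (Theorem \ref{thm:mellin}) by sending the translates of $V$ to infinity, where they become an arrangement of subtori. This gives:

\begin{thmx}\label{thm:C}
If $\dim\Delta=n$, the complement of the closed coamoeba of $f$ in $(\R/2\pi\Z)^n$ has at most $n!\Vol(\Delta)$ components.
\end{thmx}

Finally we consider higher codimension. A set $X\subseteq\R^n$ is \emph{$k$-convex} if $\tH_k(X\cap\Pi;\Z)\to\tH_k(X;\Z)$ is injective for every affine subspace $\Pi$ of dimension $k+1$. In answer to a question of Sturmfels, Henriques \cite{He} proved that amoeba complements in codimension $k+1$ satisfy this condition on non-negative classes, and he conjectured that they are $k$-convex. Bushueva and Tsikh \cite{BT} settled the case of complete intersections, and Nisse and Sottile \cite{NS2} the analogue for coamoebas. The analogue for abstract tropical varieties is false \cite{AB}. Here we pass to the variety by Alexander duality and separate disjoint pieces (Theorem \ref{thm:convex}):

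\begin{thmx}\label{thm:D}
The complement of the amoeba of a closed subvariety of $T$ of pure codimension $k+1$ is $k$-convex.
\end{thmx}

\tableofcontents

\section{Positive systems and embedding of hypersurfaces}

In this section we adapt \cite[Section 1]{MP} to an arbitrary hypersurface. We write $f=\sum_\alpha c_\alpha z^\alpha$, and we denote by $\widehat X$ the one-point compactification of a space $X$.

\begin{definition}
A basis $z_1,\dots,z_n$ of the character lattice of $T$ is a \emph{positive system} for $f$ if $f$, divided by one of its terms, has the form $1+z_1\cdots z_n\,g$ with $g\in\C[z_1,\dots,z_n]$.
\end{definition}

\begin{lemma}
Every nonzero Laurent polynomial admits a positive system.
\end{lemma}

\begin{proof}
Choose a primitive cocharacter $v_1$ that attains its minimum on $\Delta$ at a single vertex $\alpha$. Complete it to a basis $v_1,\dots,v_n$, and add a large multiple of $v_1$ to each of $v_2,\dots,v_n$. Then $\pair{\alpha'-\alpha}{v_i}\geq1$ for all $i$ and all exponents $\alpha'\neq\alpha$ of $f$. The dual basis is a positive system.
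\end{proof}

\begin{proposition}\label{prop:wedge}
For all $k$ we have $\tH_k(M;\Z)\cong\tH_k(T;\Z)\oplus H_c^{2n-k-1}(V;\Z)$.
\end{proposition}

\begin{proof}
A positive system embeds $T$ in $\C^n\subset\mathbb S^{2n}$. The polynomial $1+z_1\cdots z_n\,g$ equals $1$ on the union $\mathcal B$ of the coordinate hyperplanes. Hence $V$ is closed in $\C^n$ and disjoint from $\mathcal B$, so that $\mathbb S^{2n}\setminus M=\widehat V\vee\widehat{\mathcal B}$. Now apply Alexander duality to $M$ and to $T=\mathbb S^{2n}\setminus\widehat{\mathcal B}$.
\end{proof}

In degree $n$, the first summand accounts for one toric cycle, namely that of a small torus around the origin. We now deal with all the others.

\section{Independence of toric cycles}

Let $C_1,\dots,C_r$ be the components of $\R^n\setminus\A$, and write $\nu_j,g_j$ for $\nu_{C_j},g_{C_j}$. Fix points $x_j\in C_j$, and a number $\delta>0$ such that the open ball $Q_j$ with centre $x_j$ and radius $\delta$ lies in $C_j$. We put $T_j=\Log^{-1}(x_j)$, and we fix a field $\F$.

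For $\zeta=(\zeta_1,\dots,\zeta_N)\in T^N$ we set
\[
F_\zeta(z)=\prod_{i=1}^N f(\zeta_iz),\qquad M_\zeta=\{z\in T\mid F_\zeta(z)\neq0\}.
\]
Let $B=\{z\in T\mid |\Log z|<\delta\}$. If $\zeta\in B^N$, then $M_\zeta$ contains all the tori $T_j$.

\begin{lemma}\label{lem:translate}
Suppose that $\sum_j\lambda_j[T_j]=0$ in $H_n(M;\F)$. Then, for every $N$, the same relation holds in $H_n(M_\zeta;\F)$ for all $\zeta$ in a dense subset of $B^N$.
\end{lemma}

\begin{proof}
A morphism of complex algebraic varieties is a topologically locally trivial fibration over a nonempty Zariski open subset of an irreducible target \cite[Corollaire 5.1]{Ve}. Let $G\subseteq T^N$ be such a subset for the projection
\[
\{(z,\zeta)\in T\times T^N\mid F_\zeta(z)\neq0\}\longrightarrow T^N.
\]
The groups $H_n(M_\zeta;\F)$ form a local system on $G$. Since $T_j\times B^N$ is contained in the total space, each $[T_j]$ is a flat section over $G\cap B^N$. This set is dense in $B^N$. It is also connected, being the complement of a proper analytic subset in a connected complex manifold.

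By hypothesis, $\sum_j\lambda_jT_j$ bounds a chain in $M$. The support of this chain is compact, so it lies in $M_\zeta$ for all $\zeta$ near $(1,\dots,1)$. Thus the flat section $\sum_j\lambda_j[T_j]$ vanishes at some point of $G\cap B^N$, and hence everywhere.
\end{proof}

The next lemma is a form of Purbhoo's theorem \cite{Pu}; we include the short proof.

\begin{lemma}\label{lem:dominant}
For every $\varepsilon>0$ there are an integer $N$, a nonempty open set $U\subseteq B^N$, and monomials $m_1,\dots,m_r$ with complex coefficients, such that
\[
|m_j/F_\zeta-\delta_{ij}|<\varepsilon\quad\text{on }T_i,\qquad\text{for all }i,j\text{ and all }\zeta\in U .
\]
Here $\delta_{ij}$ is the Kronecker symbol.
\end{lemma}

\begin{proof}
The inequalities are open conditions on $\zeta$, so it is enough to find one $\zeta$. Let $N=k^n$, and let $\zeta$ list the $k$-torsion points of $T$. Expand $g_j=\sum_a b_{j,a}z^a$ in a Laurent series on $\Log^{-1}(C_j)$. There we have
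\[
F_\zeta=m_j\exp\Big(N\sum_{a\in k\Z^n\setminus\{0\}}b_{j,a}z^a\Big),\qquad m_j=\pm e^{Nb_{j,0}}z^{N\nu_j}.
\]
On $T_j$ the terms $b_{j,a}z^a$ decay exponentially in $|a|$. Hence $m_j/F_\zeta\to1$ uniformly on $T_j$ as $k\to\infty$.

The mean of $\log|f|$ over $\Log^{-1}(x)$ is a convex function of $x\in\R^n$, the Ronkin function \cite{PR}. On $C_j$ it equals the affine function $L_j(x)=\re b_{j,0}+\pair{\nu_j}{x}$. By convexity, $L_j\leq L_i$ on $C_i$. For $i\neq j$ we have $\nu_i\neq\nu_j$ by Theorem \ref{thm:order}, and $C_i$ is open, so $L_j(x_i)<L_i(x_i)$. Therefore, on $T_i$,
\[
|m_j/F_\zeta|=e^{N(L_j(x_i)-L_i(x_i))}\,|m_i/F_\zeta|\longrightarrow0 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:split}
There exists $\varepsilon>0$, depending only on $\delta$ and on the points $x_j$, with the following property. Let $X\subseteq T$ be a Stein open set containing all the $T_j$. Suppose that $\varphi_1,\dots,\varphi_r$ are holomorphic on $X$, and that $|\varphi_j-\delta_{ij}|<\varepsilon$ on $T_i$ for all $i,j$. Then the classes $[T_j]$ are independent in $H_n(X;\F)$.
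\end{lemma}

\begin{proof}
Choose an integer $R$ with $e^{R\delta/\sqrt n}>4r$. Then choose $\varepsilon<1/(2r)$ such that $\varepsilon e^{R|x_i-x_j|}<1$ for all $i,j$. Put
\[
K=\bigcup_jT_j,\qquad \Omega=X\cap\Log^{-1}\Big(\bigcup_jQ_j\Big).
\]
We claim that the holomorphic hull of $K$ in $X$ is contained in $\Omega$. Let $y\in X\setminus\Omega$.

Suppose first that $|\varphi_j(y)|\leq1/(2r)$ for all $j$. Then $1-\sum_j\varphi_j$ has modulus at least $1/2$ at $y$, and less than $r\varepsilon<1/2$ on $K$.

Suppose now that $|\varphi_j(y)|>1/(2r)$ for some $j$. Since $\Log y\notin Q_j$, there is a vector $a$, equal to $\pm R$ times a coordinate vector, with $\pair{a}{\Log y-x_j}>\log(4r)$. The function $e^{-\pair{a}{x_j}}z^a\varphi_j$ has modulus greater than $2$ at $y$. Its modulus is less than $2$ on $T_j$, and less than $1$ on the other tori. This proves the claim.

By \cite[Theorem 5.1.6]{Ho}, there is a smooth strictly plurisubharmonic exhaustion function $u$ on $X$ that is negative on $K$ and positive outside $\Omega$. After a small perturbation, $u$ is a Morse function with regular value $0$, and $K\subseteq Y\subseteq\Omega$ for $Y=\{u\leq0\}$. The critical points of $u$ have index at most $n$. Hence $H_{n+1}(X,Y;\F)=0$, and $H_n(Y;\F)$ injects into $H_n(X;\F)$.

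Finally, the classes $[T_j]$ are independent in $H_n(Y;\F)$, because they are independent in the homology of the larger set $\bigsqcup_j\Log^{-1}(Q_j)$.
\end{proof}

\begin{theorem}\label{thm:toric}
The classes $[T_1],\dots,[T_r]$ are independent in $H_n(M;\F)$ for every field $\F$. They form a basis of a direct summand of $H_n(M;\Z)$.
\end{theorem}

\begin{proof}
Suppose that $\sum_j\lambda_j[T_j]=0$ in $H_n(M;\F)$. Take $\varepsilon$ as in Lemma \ref{lem:split}, and then $N$, $U$ and $m_j$ as in Lemma \ref{lem:dominant}. By Lemma \ref{lem:translate}, the relation holds in $H_n(M_\zeta;\F)$ for some $\zeta\in U$. The variety $M_\zeta$ is smooth and affine, so Lemma \ref{lem:split} applies with $\varphi_j=m_j/F_\zeta$. Hence all the $\lambda_j$ vanish.

Since $M$ is smooth and affine of dimension $n$, the group $H_n(M;\Z)$ is free of finite rank. The map $\Z^r\to H_n(M;\Z)$ is injective modulo every prime, so it is split injective.
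\end{proof}

Together with Proposition \ref{prop:wedge}, this bounds the number of components by the topology of $V$ alone.

\begin{corollary}\label{cor:bound}
The set $\R^n\setminus\A$ has at most $1+\rk H_c^{n-1}(V;\Z)$ components.\hfill\qedsymbol
\end{corollary}

\begin{remark}
For singular hypersurfaces this can improve on the bound $|\Delta\cap\Z^n|$ of Theorem \ref{thm:order}. If $V\subset(\C^*)^2$ consists of three general lines through a common point, then $H^1_c(V;\Z)$ has rank $8$. So there are at most $9$ components, whereas $\Delta$ has $10$ lattice points.
\end{remark}

\section{The shell of a coamoeba}

In this section and in the next one we assume that $\dim\Delta=n$. We regard Laurent polynomials as functions of $w=x+\ii\theta\in\C^n$, by setting $z^\alpha=e^{\pair{\alpha}{w}}$. Let $\CC\subseteq\R^n$ be the closure of $\{\im w\mid f(w)=0\}$; this is the periodic lift of the closed coamoeba. We put $h(x)=\max_{\alpha\in\Delta}\pair{\alpha}{x}$.

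Lemmas \ref{lem:growth} and \ref{lem:chamber} are known in substance (see \cite{NP,Jo,NS1,FJ}). We prove them in the form that we need.

\begin{lemma}\label{lem:growth}
Every point of $\R^n\setminus\CC$ has a neighbourhood $\Theta$ such that, for some $c>0$,
\[
|f(x+\ii\theta)|\geq c\,e^{h(x)}\qquad\text{for all }x\in\R^n,\ \theta\in\Theta .
\]
\end{lemma}

\begin{proof}
Let $\Theta$ be a closed ball around the point, contained in an open ball $\Theta'$ that misses $\CC$. Suppose that $e^{-h(x_k)}f(x_k+\ii\theta_k)\to0$, with $\theta_k\to\theta\in\Theta$. The Laurent polynomials $w\mapsto e^{-h(x_k)}f(x_k+w)$ have bounded coefficients. Each of them has a vertex coefficient of the same modulus as the corresponding coefficient of $f$. Hence a subsequence converges to a nonzero Laurent polynomial, which vanishes at $\ii\theta$. The members of the sequence have no zeros in $\R^n+\ii\Theta'$, and this contradicts Hurwitz's theorem.
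\end{proof}

Let $e=[\alpha,\alpha+\ell a]$ be an edge of $\Delta$, with $a$ primitive. The sum of the terms of $f$ with exponent in $e$ factors as
\[
f_e(w)=c_\alpha e^{\pair{\alpha}{w}}\prod_{b}\big(1-e^{\pair{a}{w}-b}\big),
\]
where $b$ runs over $\ell$ complex numbers, which we call the \emph{roots} of $e$. Thus the zero set of $\prod_ef_e$ is an arrangement of subtori of $T$.

Choose $v\in\R^n$ that attains its maximum on $\Delta$ exactly along $e$. Then
\begin{equation}\label{eq:limit}
e^{-th(v)}f(w+tv)\longrightarrow f_e(w)\qquad(t\to+\infty)
\end{equation}
locally uniformly. For $\theta\notin\CC$, Lemma \ref{lem:growth} gives
\begin{equation}\label{eq:edgebound}
e^{-th(v)}|f(x+tv+\ii\theta)|\geq c\,e^{\pair{\alpha}{x}}\max\big(1,e^{\pair{a}{x}}\big)^{\ell}\qquad(x\in\R^n,\ t\geq0).
\end{equation}

\begin{definition}
The \emph{shell} of $f$ is the union of the hyperplanes $\pair{a}{\theta}=\im b+2\pi k$, taken over all edges, all their roots $b$, and all $k\in\Z$. A \emph{chamber} is a component of its complement.

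A \emph{frame} is a choice of $n$ edges with linearly independent directions $a_1,\dots,a_n$, together with a root $b_i$ of each. It defines a map $\kappa=(\kappa_1,\dots,\kappa_n)\colon\R^n\to\Z^n$ by
\[
\kappa_i(\theta)=\Big\lfloor\frac{\pair{a_i}{\theta}-\im b_i}{2\pi}\Big\rfloor .
\]
A \emph{box} is a fibre of $\kappa$, for some frame.
\end{definition}

By \eqref{eq:limit} and \eqref{eq:edgebound}, a point outside $\CC$ does not lie on the shell.

\begin{lemma}\label{lem:chamber}
Two points $\theta,\theta'\notin\CC$ that lie in the same chamber lie in the same component of $\R^n\setminus\CC$.
\end{lemma}

\begin{proof}
Choose a continuous branch of $\arg f$ on $\R^n+\ii\theta$. For a vertex $\alpha$ of $\Delta$, consider the set of those $x$ at which the term of exponent $\alpha$ has modulus more than twice the sum of the moduli of the others. This set is nonempty and convex. On it, our branch stays within $\pi/2$ of a fixed number
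\[
A_\alpha(\theta)\in\arg c_\alpha+\pair{\alpha}{\theta}+2\pi\Z .
\]
The differences $A_{\alpha'}(\theta)-A_\alpha(\theta)$ do not depend on the branch.

Let $e=[\alpha,\alpha']$ be an edge, with $\alpha'=\alpha+\ell a$. Apply \eqref{eq:limit} on a long segment of the line $\R a+\ii\theta$. We find that $A_{\alpha'}(\theta)-A_\alpha(\theta)$ is the increment of $\arg f_e$ along that line. This increment is defined and continuous for all $\theta$ off the shell, and modulo $2\pi$ it differs from $\pair{\alpha'-\alpha}{\theta}$ by a constant. Summing along a path of edges, we conclude that for any two vertices the number
\begin{equation}\label{eq:same}
A_{\alpha'}(\theta)-A_\alpha(\theta)-\pair{\alpha'-\alpha}{\theta}
\end{equation}
is unchanged when $\theta$ is replaced by $\theta'$.

Moving $\theta'$ slightly, we may assume that $\xi=\theta'-\theta$ attains its minimum and its maximum on $\Delta$ at single vertices $\alpha$ and $\alpha'$. Fix $x\in\R^n$, and consider the function $\lambda\mapsto f(x+\ii\theta+\lambda\xi)$ on the strip $0\leq\im\lambda\leq1$. It has no zeros on the boundary. By the argument principle, $2\pi$ times the number of its zeros is
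\[
\big(A_{\alpha'}(\theta)-A_\alpha(\theta)\big)-\big(A_{\alpha'}(\theta')-A_\alpha(\theta')\big)+\pair{\alpha'-\alpha}{\xi},
\]
and this vanishes by the invariance of \eqref{eq:same}. So $f$ has no zeros with imaginary part on the segment $[\theta,\theta']$. The same holds for all nearby parallel segments, and therefore $[\theta,\theta']$ misses $\CC$.
\end{proof}

From now on $\theta_1,\dots,\theta_r\in\R^n\setminus\CC$ represent distinct components of the complement of the closed coamoeba in $(\R/2\pi\Z)^n$. For a box $D$ with indicator function $1_D$, we define the Laurent polynomials
\[
E_{D,j}(q)=\sum_{m\in\Z^n}q^{-m}\,1_D(\theta_j+2\pi m),\qquad q=(q_1,\dots,q_n).
\]

\begin{lemma}\label{lem:rank}
The matrix $(E_{D,j}(q))$, whose rows are indexed by all boxes, has rank $r$ over $\C(q)$.
\end{lemma}

\begin{proof}
Suppose that the columns are dependent. Clearing denominators and taking constant terms, we obtain a nonzero, finitely supported function $\gamma$ on the set $\{\theta_j+2\pi m\}$ whose sum over every box is zero. The points of this set lie in distinct chambers. For different $j$ this follows from Lemma \ref{lem:chamber}, and for equal $j$ from the fact that the edge directions span $\R^n$.

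Consider the Heaviside functions of the hyperplanes of the shell, as functions on its complement. On the support of $\gamma$, the indicator function of any single point is a product of them. So it is enough to show that $\gamma$ pairs to zero with every such product.

Following Varchenko and Gelfand \cite{VG}, we first reduce to hyperplanes with independent normals. Take hyperplanes whose normals form a minimal dependent set. They can be defined by affine functions $\lambda_1,\dots,\lambda_p$ whose sum is a constant $\leq0$, and then $\prod_i1_{\{\lambda_i>0\}}=0$. Changing the sign of $\lambda_i$ replaces its Heaviside function $H$ by $1-H$. Thus any product of Heaviside functions of these $p$ hyperplanes is a linear combination of shorter products, and the reduction follows by induction.

A family of hyperplanes with independent normals can be completed to a frame. Hence the product of their Heaviside functions is the indicator function of a disjoint union of boxes, and it pairs to zero with $\gamma$.
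\end{proof}

\section{Euler--Mellin integrals}

For $k\geq1$, let $I_k$ be the space of Laurent polynomials whose exponents lie in the interior of $k\Delta$. The distance of these exponents from the boundary of $k\Delta$ is at least some $2\eta>0$, independent of $k$. Fix $s\in\R^n$ with $|s|<\eta$. For $\theta\notin\CC$ we define a linear functional $P_\theta$ on $I=\bigoplus_{k\geq1}I_k$ by
\[
P_\theta(p,k)=\int_{\R^n+\ii\theta}\frac{e^{\pair{s}{w}}p(w)}{f(w)^k}\,dx\qquad(p\in I_k).
\]
By Lemma \ref{lem:growth}, the integrand decays exponentially.

\begin{lemma}\label{lem:dimension}
The functionals $P_\theta$, for $\theta\notin\CC$, span a space of dimension at most $n!\Vol(\Delta)$.
\end{lemma}

\begin{proof}
Let $S=\bigoplus_{k\geq0}\C[k\Delta\cap\Z^n]$ be the graded semigroup ring of $\Delta$. Its ideal $I$ is the canonical module, and it is Cohen--Macaulay of dimension $n+1$ \cite[Theorem 6.3.5]{BH}. Its multiplicity is $n!\Vol(\Delta)$.

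Write $\partial_i=\partial/\partial w_i$. For $f$ in a dense open subset of the space of polynomials supported in $\Delta$, the elements $f,\partial_1f,\dots,\partial_nf$ of degree one form a system of parameters of $S$ \cite[Section 4]{Ba}. For such $f$ we have
\[
\dim_\C I/(f,\partial_1f,\dots,\partial_nf)I=n!\Vol(\Delta).
\]
For $p\in I_k$, cancellation and integration by parts give
\[
P_\theta(fp,k+1)=P_\theta(p,k),\qquad kP_\theta(p\,\partial_if,k+1)=P_\theta(\partial_ip+s_ip,k).
\]
These relations do not depend on $\theta$. By induction on $k$, a functional that satisfies them is determined by its values on homogeneous lifts of a basis of the quotient. This proves the lemma for generic $f$.

In general, suppose that finitely many of the $P_\theta$ are independent. Then some square matrix of their values is nonsingular. The estimate of Lemma \ref{lem:growth} on these finitely many planes persists when the coefficients of $f$ are slightly perturbed within $\Delta$. So the entries of the matrix depend continuously on $f$, and we are reduced to the generic case.
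\end{proof}

The next lemma plays the role of Lemma \ref{lem:translate}.

\begin{lemma}\label{lem:translate2}
Suppose that $\sum_j\lambda_jP_{\theta_j}=0$. Then, for all $N\geq1$, $p\in I_N$ and $y_1,\dots,y_N\in\R^n$,
\[
\sum_j\lambda_j\int_{\R^n+\ii\theta_j}\frac{e^{\pair{s}{w}}p(w)}{f(w+y_1)\cdots f(w+y_N)}\,dx=0 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:growth}, the left hand side is a holomorphic function of $y$ on a tube $\{|\im y_i|<\delta'\}\subset(\C^n)^N$. A derivative of order $d$ of $1/f$ has the form $p'/f^{d+1}$, with $p'$ supported in $d\Delta$. Hence every derivative of order $d$ of the left hand side at $y=0$ has the form $\sum_j\lambda_jP_{\theta_j}(p'',N+d)$, with $p''\in I_{N+d}$. All these derivatives vanish, and the tube is connected.
\end{proof}

We now send the translates to infinity. The resulting relations are indexed by the independent sets of the arrangement $\{\prod_ef_e=0\}$ and by the points in which they meet, like the generators $e_{W,A}$ of top degree in \cite[Section 5]{MP}.

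\begin{lemma}\label{lem:boxes}
Let $s$ be sufficiently small, and put $q=(e^{2\pi\ii s_1},\dots,e^{2\pi\ii s_n})$. If $\sum_j\lambda_jP_{\theta_j}=0$, then $\sum_j\lambda_jE_{D,j}(q)=0$ for every box $D$.
\end{lemma}

\begin{proof}
Fix a frame, with edges $e_i=[\alpha_i,\alpha_i+\ell_ia_i]$ and roots $b_i$. Let $m=\sum_i\mu_ia_i$ be a point of $\Z^n$ with $0<\mu_i\leq1$. Write $s=\sum_i\sigma_ia_i$ and $\tau_i=\mu_i+\sigma_i$. There are finitely many frames and finitely many such $m$, so for small $s$ we always have $0<\tau_i<2$.

Consider the Laurent polynomial
\[
p(w)=e^{\pair{m}{w}}\prod_{i=1}^n\bigg(\frac{f_{e_i}(w)}{1-e^{\pair{a_i}{w}-b_i}}\bigg)^2 .
\]
Its exponents lie in the interior of the parallelepiped $2e_1+\dots+2e_n\subseteq2n\Delta$, so $p\in I_{2n}$.

Choose $v_i$ for the edge $e_i$ as in \eqref{eq:limit}. Apply Lemma \ref{lem:translate2} with $N=2n$, taking each of the vectors $tv_1,\dots,tv_n$ twice, and multiply by $e^{2t\sum_ih(v_i)}$. By \eqref{eq:edgebound}, the integrands are bounded, uniformly in $t\geq0$, by a constant multiple of the integrable function
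\[
\prod_ie^{\tau_i\pair{a_i}{x}}\max\big(1,e^{\pair{a_i}{x}}\big)^{-2}.
\]
Letting $t\to+\infty$ and using \eqref{eq:limit}, we obtain
\[
\sum_j\lambda_j\int_{\R^n+\ii\theta_j}\ \prod_{i=1}^n\frac{e^{\tau_i\pair{a_i}{w}}}{\big(1-e^{\pair{a_i}{w}-b_i}\big)^2}\,dx=0 .
\]

In the variables $u_i=\pair{a_i}{w}$, each integral is a product of integrals over lines. We can move the $i$-th line to $b_i+\pi\ii+2\pi\ii\kappa_i(\theta_j)+\R$ without crossing a pole. The $i$-th factor then equals
\[
e^{2\pi\ii\tau_i\kappa_i(\theta_j)}\cdot e^{\tau_i(b_i+\pi\ii)}\int_\R\frac{e^{\tau_iu}}{(1+e^u)^2}\,du ,
\]
where everything except the first exponential is nonzero and independent of $j$. Therefore
\begin{equation}\label{eq:characters}
\sum_j\lambda_j\,e^{2\pi\ii\,\sigma\cdot\kappa(\theta_j)}\,e^{2\pi\ii\,\mu\cdot\kappa(\theta_j)}=0 .
\end{equation}

Let $\Gamma\subseteq\Z^n$ be the image of the map $m'\mapsto(\pair{a_i}{m'})_i$ on $\Z^n$. As $m$ varies, $k\mapsto e^{2\pi\ii\,\mu\cdot k}$ runs over all the characters of the finite group $\Z^n/\Gamma$. By Fourier inversion, \eqref{eq:characters} gives, for every $k\in\Z^n$,
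\[
\sum_{j\,:\,\kappa(\theta_j)\in k+\Gamma}\lambda_j\,e^{2\pi\ii\,\sigma\cdot\kappa(\theta_j)}=0 .
\]
Put $D=\kappa^{-1}(k)$. An index $j$ occurs in this sum exactly when $\theta_j+2\pi m'\in D$ for some $m'\in\Z^n$. This $m'$ is unique, and $e^{2\pi\ii\,\sigma\cdot\kappa(\theta_j)}=e^{2\pi\ii\,\sigma\cdot k}q^{-m'}$. So the sum is a nonzero multiple of $\sum_j\lambda_jE_{D,j}(q)$.
\end{proof}

\begin{theorem}\label{thm:mellin}
For all $s$ in a dense open subset of a neighbourhood of $0\in\R^n$, the functionals $P_{\theta_1},\dots,P_{\theta_r}$ are linearly independent. In particular $r\leq n!\Vol(\Delta)$, and Theorem \ref{thm:C} holds.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:rank}, some $r\times r$ minor of $(E_{D,j}(q))$ is a nonzero Laurent polynomial. It does not vanish at $q=e^{2\pi\ii s}$ for $s$ in a dense open subset of $\R^n$. For small $s$ in this subset, Lemma \ref{lem:boxes} gives the independence. The bound then follows from Lemma \ref{lem:dimension}.
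\end{proof}

\section{Higher codimension}

In this section $V\subset T$ is a closed subvariety of pure dimension $m=n-k-1$, and $\A=\Log(V)$. We assume that $m\geq1$, since for $m=0$ there is nothing to prove. Let $\Pi$ be an affine subspace of dimension $k+1$. After translating $V$, we can choose orthonormal coordinates $x=(x',x'')\in\R^m\times\R^{k+1}$ in which $\Pi=\{x'=0\}$.

A piecewise linear reduced $k$-cycle $c$ in $\Pi\setminus\A$ bounds a unique $(k+1)$-chain $D$ in $\Pi$. The multiplicity $\omega(x'')$ of $D$ is an integer valued function with bounded support, locally constant away from $c$. The restriction of $\omega$ to $\Pi\cap\A$ is the Alexander dual of $c$ in $H^0_c(\Pi\cap\A;\Z)$. If it vanishes, then $D$ misses $\A$, and $c$ bounds in $\Pi\setminus\A$.

Let $\psi=(\psi_1,\dots,\psi_m)$ be the real linear combinations of $\log z_1,\dots,\log z_n$ whose real parts are the coordinates $x'$. They are multivalued, but $d\psi=d\psi_1\wedge\dots\wedge d\psi_m$ is a holomorphic form on $T$. We write $|d\psi|^2$ for the associated non-negative measure on $V$.

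Henriques \cite{He} and Bushueva and Tsikh \cite{BT} also argue by integration. What removes their hypotheses is the freedom to insert an arbitrary holomorphic function in the next lemma.

\begin{lemma}\label{lem:stokes}
Suppose that $c$ bounds in $\R^n\setminus\A$, and let $\varepsilon>0$ be sufficiently small. Then $W(z)=\omega(x''(z))$ is defined and locally constant near $V\cap\{|x'|\leq\varepsilon\}$. Moreover there is a smooth function $\rho(x')$, positive for $|x'|<\varepsilon$ and zero elsewhere, such that
\[
\int_V g\,W\rho\,|d\psi|^2=0\qquad\text{for every holomorphic function $g$ on $T$.}
\]
\end{lemma}

\begin{proof}
Let $c=\partial D'$, with $D'$ a piecewise linear chain in $\R^n\setminus\A$. Let $3\varepsilon$ be less than the distance from $D'$ to $\A$; the first assertion follows.

Take a smooth radial function on $\R^n$ that is positive on the open ball of radius $\varepsilon$ and zero elsewhere. Convolving it with the closed current $D-D'$, we get a closed $m$-form $\beta$ with compact support. Since $m<n$, we have $\beta=d\alpha$ for a form $\alpha$ with compact support.

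Near $\A$ the chain $D'$ does not contribute to $\beta$, and $\omega$ is constant on the relevant $\varepsilon$-balls. Hence, near $\A$,
\[
\beta=\pm\,\omega(x'')\rho(x')\,dx'_1\wedge\dots\wedge dx'_m ,
\]
where $\rho$ is the integral of the radial function over $x''$.

The map $\Log$ is proper, and $d(g\,d\psi)$ vanishes on $V$, being a holomorphic form of degree $m+1$. The current of integration on $V$ is closed \cite{Le}, so
\[
\int_V\Log^*\beta\wedge g\,d\psi=\int_Vd\big(\Log^*\alpha\wedge g\,d\psi\big)=0 .
\]
Finally, $dx'_1\wedge\dots\wedge dx'_m\wedge d\psi=2^{-m}\,\overline{d\psi}\wedge d\psi$, which on $V$ is a nonzero constant times $|d\psi|^2$.
\end{proof}

\begin{lemma}\label{lem:positive}
If $\omega$ does not vanish identically on $\Pi\cap\A$, then $\int_VW^2\rho\,|d\psi|^2>0$.
\end{lemma}

\begin{proof}
The set of those $z\in V$ with $\Log z\in\Pi$ and $W(z)\neq0$ is nonempty and compact, and it is open in $V\cap\Log^{-1}(\Pi)$. Let $z_0$ be a point of this set at which $|\Log z|^2$ is maximal.

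Near $z_0$, the fibre of a branch of $\psi|_V$ through $z_0$ is contained in this set. A strictly plurisubharmonic function, such as $|\Log z|^2$, has no local maximum on an analytic set of positive dimension. Hence $z_0$ is isolated in the fibre. So $\psi\colon V\to\C^m$ is finite near $z_0$, and its generic rank there is $m$. Thus every neighbourhood of $z_0$ has positive measure, and $W^2\rho>0$ near $z_0$.
\end{proof}

\begin{theorem}\label{thm:convex}
The map $\tH_k(\Pi\setminus\A;\Z)\to\tH_k(\R^n\setminus\A;\Z)$ is injective.
\end{theorem}

\begin{proof}
Let $c$ represent a class in the kernel. Choose $R$ such that $\omega$ vanishes for $|x''|\geq R$, and put
\[
K=V\cap\{|x'|\leq\varepsilon,\ |x''|\leq R\}.
\]
This compact set is holomorphically convex in $T$, because $V$ is cut out by Laurent polynomials and a compact convex subset of $\R^n$ is cut out by monomial inequalities.

The function $W$ is locally constant, hence holomorphic, on a neighbourhood of $K$ in $T$. By the Oka--Weil theorem \cite[Corollary 5.2.9]{Ho}, it is a uniform limit on $K$ of holomorphic functions $g$ on $T$. The finite signed measure $W\rho\,|d\psi|^2$ is supported on $K$, so Lemma \ref{lem:stokes} gives
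\[
\int_VW^2\rho\,|d\psi|^2=0 .
\]
By Lemma \ref{lem:positive}, the function $\omega$ vanishes on $\Pi\cap\A$. Hence $c$ bounds in $\Pi\setminus\A$.
\end{proof}

\end{document}
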